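\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\eps{\varepsilon}
\def\Diff{{\rm Diff}}
\def\diag{{\rm diag}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}

\begin{document}

\title{$C^1$ Pesin theory with Sobolev derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $C^1$ diffeomorphisms with derivative in a Sobolev space $W^{s,p}$, we prove Pesin's stable manifold theorem and Katok's horseshoe theorem above an explicit entropy threshold, without domination or a continuous splitting. The threshold vanishes when $sp$ equals the dimension, and it is optimal for stable manifolds on surfaces. For smooth measures, any $s>0$ gives Pesin's decomposition into Bernoulli components. As an application, the geodesic flow of every negatively curved $C^2$ metric on a closed manifold is ergodic.
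\end{abstract}

\maketitle

\section{Introduction}

Stable manifolds turn Lyapunov exponents into information about orbits. On uniformly hyperbolic sets they exist as soon as the map is $C^1$ (see \cite{HPS}). Pesin \cite{P76,P77} constructed them for non-uniformly hyperbolic systems with H\"older derivative (see also \cite{R79}). The same hypothesis is used in Katok's horseshoe theorem \cite{K80} and in the ergodicity theorems of Anosov \cite{An} and Pesin \cite{P77}. How much of it is needed is an old problem.

It cannot simply be dropped. Pugh \cite{P84} found a $C^1$ diffeomorphism with a hyperbolic orbit that has no stable manifold, and Bonatti--Crovisier--Shinohara \cite{BCS} found hyperbolic measures, of zero entropy, whose points have trivial stable sets. The known $C^1$ results trade regularity for geometry. Domination gives stable manifolds \cite{M84,ABC,AB} and horseshoes \cite{Ge}. Cao--Mi--Zou \cite{CMZ} weakened domination to a continuous invariant splitting, and then obtained sub-exponential sizes, shadowing and horseshoes in that setting \cite{CMZ2}. All these hypotheses keep the stable and unstable directions uniformly apart, and none of these results reaches the ergodic part of the theory.

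\medskip
Here we assume nothing about the splitting. We replace H\"older continuity of the derivative by H\"older continuity \emph{in the mean}, and show that entropy makes up for the missing regularity. On surfaces we find the exact rate of exchange.

\medskip
Let $M$ be a closed connected Riemannian manifold of dimension $D$, with distance $d$. For $0<s\le1$ and $1\le p<\infty$, let $\Diff^1_{s,p}(M)$ be the set of $C^1$ diffeomorphisms such that, locally in smooth charts,
\begin{equation}\label{sob}
\|Df(\cdot+v)-Df\|_{L^p}\le C|v|^s .
\end{equation}
This holds if $Df\in W^{s,p}$. When $sp>D$ the derivative is H\"older, so we assume $sp\le D$. Then \eqref{sob} imposes no modulus of continuity on $Df$.

For an ergodic measure $\mu$ with exponents $\lambda_1\ge\dots\ge\lambda_D$ and for $0\le\tau<D$, put
$$
\Sigma_\tau(\mu,f)=\lambda_1^++\dots+\lambda_{[\tau]}^++(\tau-[\tau])\lambda^+_{[\tau]+1},\qquad \lambda^+=\max\{\lambda,0\}.
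$$
Let $E^s$ and $E^u$ be the sums of the Oseledets spaces with negative and positive exponents, and let
$$
W^s(x)=\Big\{y:\ \limsup_{n\to+\infty}\frac1n\log d(f^nx,f^ny)<0\Big\}.
$$
A \emph{local stable manifold} at $x$ is an embedded $C^1$ disk of positive dimension, centered at $x$, on which $d(f^ny,f^nz)\le C\vartheta^nd(y,z)$ for all $n\ge0$, with $\vartheta<1$. The main result is the following.

\begin{theorem}\label{stable}
Let $f\in\Diff^1_{s,p}(M)$ and let $\mu$ be an ergodic measure with
\begin{equation}\label{ent}
h_\mu(f)>\Sigma_{D-sp}(\mu,f).
\end{equation}
Then, for $\mu$-almost every $x$, the set $W^s(x)$ is an injectively immersed $C^1$ submanifold with tangent space $E^s(x)$ at $x$.

Moreover, let $-\chi$ be the largest negative exponent. For every $\eps>0$ and almost every $x$ there are $C>0$ and $C^1$ disks $W_n\subset W^s(f^nx)$, $n\ge 0$, centered at $f^nx$, of dimension $\dim E^s$ and size at least $C^{-1}e^{-\eps n}$, such that
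$$
d(f^iy,f^iz)\le Ce^{\eps n}e^{-(\chi-\eps)i}d(y,z),\qquad y,z\in W_n,\ i\ge0.
$$
\end{theorem}

If $Df\in W^{1,D}$, the theorem covers every ergodic measure of positive entropy. On a surface, \eqref{ent} reads $h_\mu(f)>\min\{1,2-sp\}\lambda_1$ for measures of saddle type, and this constant cannot be lowered.

\begin{theorem}\label{sharp}
Let $M$ be a surface, $sp<2$, and let $I\subset(0,\min\{1,2-sp\})$ be a non-empty open interval. There are a $C^1$ diffeomorphism $f$ with $Df\in W^{s,p}$ and a Bernoulli measure $\mu$ with exponents $\pm\lambda$ such that $h_\mu(f)/\lambda\in I$ and $\mu$-almost every point has no local stable manifold.
\end{theorem}

Katok's theorem also holds above the threshold.

\begin{theorem}\label{horse}
Let $f\in\Diff^1_{s,p}(M)$ and let $\mu$ be an ergodic hyperbolic measure satisfying \eqref{ent} for $f$ and for $f^{-1}$. For every $\delta>0$ there is a uniformly hyperbolic compact invariant set $K$ with $h_{\rm top}(f|_K)>h_\mu(f)-\delta$.
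\end{theorem}

By \cite{Ge}, applied to a measure on $K$, one may take $K$ to be a horseshoe. The variational principle, Ruelle's inequality and the standard properties of hyperbolic sets give the next statement.

\begin{corollary}
Let $f$ be a $C^1$ surface diffeomorphism with square integrable second derivatives. Then $h_{\rm top}(f)$, if positive, is the supremum of the entropies of the hyperbolic sets of $f$. Hence $\limsup_n\frac1n\log\#{\rm Fix}(f^n)\ge h_{\rm top}(f)$ in that case, and topological entropy is lower semicontinuous at $f$ in the $C^1$ topology.
\end{corollary}

For the ergodic theory of smooth measures, any fractional regularity is enough.

\begin{theorem}\label{vol}
Let $f\in\Diff^1_{s,1}(M)$ for some $s>0$, and assume that $f$ preserves a probability $\nu$ with continuous positive density.
\begin{enumerate}[\rm(1)]
\item The set where no exponent vanishes is, mod $0$, an at most countable union of sets $Y$ of positive measure such that, for some $q\ge1$, $f^qY=Y$ and $(f^q,\nu|_Y)$ is Bernoulli. If $f$ is Anosov, then $(f,\nu)$ is Bernoulli.
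\item Suppose that $f=\phi_{t_0}$, $t_0>0$, where $(\phi_t)$ preserves $\nu$ and is generated by a $C^1$ vector field $X$. The set where $X\ne0$ and only one exponent vanishes is, mod $0$, an at most countable union of ergodic components of the flow. If the flow is Anosov, then it is ergodic.
\end{enumerate}
\end{theorem}

Avila--Crovisier--Wilkinson \cite{ACW} record the question of ergodicity for conservative $C^1$ Anosov systems. Among flows, the most classical such systems are the geodesic flows of negatively curved $C^2$ metrics. The arguments of Hopf \cite{Ho} and Anosov \cite{An} need more than continuity of the curvature; see \cite{Br}, where the metric is $C^3$. We show that these flows satisfy \eqref{sob} automatically. To our knowledge the following was open.

\begin{theorem}\label{geo}
The geodesic flow of any $C^2$ Riemannian metric on a closed connected manifold of dimension at least two satisfies the hypotheses of Theorem \ref{vol}(2) for the Liouville measure. In particular, it is ergodic if the sectional curvature is negative.
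\end{theorem}

Two recent papers also work below H\"older regularity. SRB measures under a Dini modulus are studied in \cite{DGT}. In \cite{NS}, Pesin's entropy formula is proved for a class of non-smooth maps and flows by a method that avoids invariant manifolds, whose construction is left open there.

The main ingredient is an avoidance principle. Condition \eqref{sob} makes $f$ coincide with a $C^{1+\alpha}$ model outside a sparse family of balls of all sizes. These balls may be dense in $M$. The theory of Katok--Strelcyn \cite{KS} keeps a neighborhood of the orbit away from the singularities, which is then impossible. We show instead that whole stable manifolds pass between the balls. Indeed, orbits whose stable manifolds cross one tiny ball have few possible itineraries, and large entropy makes this unlikely. For smooth measures we run the Hopf argument for the models, somewhat as Burns--Wilkinson \cite{BW} do with fake foliations.

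\section{H\"older models from Sobolev regularity}

Throughout, $C$ denotes constants that may change from line to line. The first lemma is a variant of the Calder\'on--Zygmund truncation \cite{CZ}, with exceptional balls counted as in \cite{Ja}.

\begin{lemma}\label{model}
Let $f\in\Diff^1_{s,p}(M)$ and $\tau>D-sp$. There are $\alpha\in(0,1)$, sets $R_j$, each a union of at most $Ce^{\tau j}$ open balls of radius $e^{-j}$, and, for all large $k$, diffeomorphisms $f_k$ such that:
\begin{enumerate}[\rm(1)]
\item $f_k=f$ and $Df_k=Df$ outside $\bigcup_{j\ge k}R_j$;
\item $f_k\to f$ in the $C^1$ topology;
\item $Df_k$ has modulus of continuity $\omega_k(r)=C\min\{\omega(r),e^kr\}+Cr^\alpha$, where $\omega$ is a modulus of continuity independent of $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Embed $M$ in a Euclidean space. A partition of unity writes each component of $f$ as a finite sum of functions $u\in C^1_c(\RR^D)$, read in charts and satisfying \eqref{sob}. It suffices to modify each $u$, add up, and project back to $M$.

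Let $\varphi$ be an even mollifier supported in the unit ball. Put $\varphi_j=e^{jD}\varphi(e^j\cdot)$, $u_j=u*\varphi_j$ and $w_j=u_{j+1}-u_j$. For $z\in e^{-j}\ZZ^D$, let $o_j(z)$ be the average of $|Du(y)-Du(y')|$ over $y,y'\in B_z=B(z,2De^{-j})$. Jensen's inequality and \eqref{sob} give $\sum_zo_j(z)^p\le Ce^{j(D-sp)}$. Fix $\alpha$ with $D-sp+\alpha p\le\tau$, and call $z$ \emph{rough} if $o_j(z)>e^{-\alpha j}$. There are at most $Ce^{\tau j}$ rough points. We let $R_j$ cover the corresponding balls $B_z$.

Choose smooth $0\le\zeta_j\le1$ with $|D^i\zeta_j|\le Ce^{ij}$ for $i\le2$, equal to $0$ on $B(z,De^{-j})$ for each rough $z$, and equal to $1$ outside the rough balls $B_z$. If $y\in{\rm supp}\,\zeta_j$, its nearest lattice point is not rough. Convolution with $\varphi_{j+1}-\varphi_j$ annihilates affine functions, so the Poincar\'e inequality yields
$$
|D^i(\zeta_jw_j)|\le Ce^{(i-1-\alpha)j},\qquad i=0,1,2.
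$$
Replace $u$ by $u_k+\sum_{j\ge k}\zeta_jw_j$. The series has $C^1$ norm $O(e^{-\alpha k})$, and its derivative has modulus $C\sum_je^{-\alpha j}\min\{1,e^jr\}\le Cr^\alpha$. This gives (2) and (3). Outside $\bigcup_{j\ge k}R_j$ we have $\zeta_j=1$ and $D\zeta_j=0$ for all $j\ge k$, which gives (1).
\end{proof}

\begin{definition}
Given a large $k$ and $\eps\in(0,1)$, put $k_n=k+\lceil\eps|n|\rceil$. A sequence $(y_n)$, indexed by an interval of $\ZZ$, is a \emph{model orbit} if $y_{n+1}=f_{k_n}(y_n)$. It is \emph{clean} if $y_n\notin R_j$ whenever $j\ge k_n$.
\end{definition}

A clean sequence is a model orbit if and only if it is an orbit of $f$. We study model orbits in charts, using the following standard facts. Write $v=(v',v'')\in\RR^{D'}\times\RR^{D''}=\RR^D$ and $|v|=\max\{|v'|,|v''|\}$.

\begin{lemma}\label{hp}
Given $\beta>0$ and $C_0$, there are $\xi_*,C>0$ with the following property. Let $F_t$, $t\ge0$, be $C^1$ maps of $\RR^D$ fixing $0$, with $DF_t(0)=\diag(A_t,B_t)$, $\|DF_t(0)^{\pm1}\|\le C_0$, and
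$$
\|A_t^{-1}\|,\ \|B_t\|\le e^{-3\beta/4},\qquad \|DF_t-DF_t(0)\|\le\xi_t\le\xi_*.
$$
Write $v_{t+1}=F_t(v_t)$, $P_n(v_0)=v_n'$, $J_n=\prod_{t<n}|\det A_t|$ and $\Delta=\sum_t\xi_t$.
\begin{enumerate}[\rm(a)]
\item $|v_t|\le\max\{e^{-\beta t/2}|v_0''|,\ e^{-\beta(n-t)/2}|v_n'|\}$ for $0\le t\le n$.
\item The points with bounded orbit form a $C^1$ graph over $\RR^{D''}$ of slope at most $1$, tangent to $\RR^{D''}$ at $0$. The map $F_t$ multiplies distances between such orbits by at most $\|B_t\|+\xi_t$.
\item Each $P_n(\cdot,v'')$ is an expanding diffeomorphism of $\RR^{D'}$ with Jacobian between $e^{-C\Delta}J_n$ and $e^{C\Delta}J_n$. The level sets of $P_n$ are graphs over $\RR^{D''}$ of slope at most $C\sup\xi_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cone $|v'|\ge|v''|$ is invariant and expanded by $e^{\beta/2}$, and always $|F_t(v)''|\le e^{-\beta/2}|v|$. This gives (a). Item (b) is the Hadamard--Perron theorem \cite[Theorem 6.2.8]{KH}. The images of a plane $v''={\rm const}$ are graphs over $\RR^{D'}$ of slope at most $1$, and the induced maps of $\RR^{D'}$ have derivative $A_t+O(\xi_t)$. Finally, the cone $|w'|\ge C(\sup\xi_t)|w''|$ is invariant under each $DF_t$, so it meets $\ker DP_n$ only at $0$. This gives (c).
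\end{proof}

Consider an invariant set of Oseledets regular points on which $\dim E^s=D''$ and the negative exponents are at most $-\chi$. Fix
\begin{equation}\label{be}
0<\beta<\chi/2,\qquad 0<\eps\le\alpha\beta/10,\qquad \eps<1.
\end{equation}
Lyapunov norms (see \cite[Supplement]{KH}; they involve only the linear cocycle) give, almost everywhere, measurable isomorphisms $L(x):\RR^D\to T_xM$ with $L(x)\RR^{D''}=E^s(x)$, and a function $\ell\ge1$, such that
$$
\|L\|\le1,\qquad\|L^{-1}\|\le\ell,\qquad\ell\circ f^{\pm1}\le e^\eps\ell .
$$
Moreover $L(fx)^{-1}Df(x)L(x)=\diag(A,B)$ is bounded with bounded inverse, $\|B\|\le e^{-\chi+\eps}$ and $\|A^{-1}\|\le e^\eps$. If the remaining exponents are at least $\chi$, then $\|A^{-1}\|\le e^{-\chi+\eps}$.

Suppose that the forward orbit of $x$ is clean. For $r>0$ we use the charts
$$
\Psi_t(v)=\exp_{f^tx}\big(r_tL(f^tx)v\big),\qquad r_t=re^{-\beta t}.
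$$
Let $F_t=\Psi_{t+1}^{-1}\circ f_{k_t}\circ\Psi_t$ on the unit box $|v|\le1$, extended by a fixed cutoff so as to be linear for $|v|\ge2$. Then $F_t(0)=0$ and $DF_t(0)=e^\beta\diag(A,B)$, and we may take
\begin{equation}\label{xi}
\xi_t=C\ell(f^tx)\,\omega_{k_t}(Cr_t),\qquad\text{so that}\qquad \Delta\le C\ell(x)(e^kr+r^\alpha).
\end{equation}
Thus Lemma \ref{hp} applies when $r$ is small. Orbits that stay in the unit box correspond to model orbits. The same construction applies backward in time.

\section{Proofs of Theorem \ref{stable} and Theorem \ref{horse}}

Let $\mu$ satisfy \eqref{ent} and write $h=h_\mu(f)$. Taking $\tau>D-sp$ close to $D-sp$, then $\theta>0$ close to $\lambda^+_{[\tau]+1}$, and then $\gamma>0$ small, we have
\begin{equation}\label{gap}
h>\tau\theta+S+5\gamma,\qquad\text{where }S=\sum_i(\lambda_i-\theta)^+.
\end{equation}
We use the models of Lemma \ref{model} for this $\tau$.

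\subsection{Avoidance of rough balls from large entropy}

The next lemma adapts the covering argument of Ruelle \cite{R78}.

\begin{lemma}\label{cover}
There are a continuous function $\psi$ with $\int\psi\,d\mu<S+\gamma$ and a $C^1$ neighborhood $\cU$ of $f$ such that the following holds for every $\eta>0$. Let $g_0,\dots,g_{m-1}\in\cU$, and let $B$ be a ball of radius at most $e^{-\theta m}$. The sequences $y_{i+1}=g_i(y_i)$ with
$$
y_0\in B,\qquad\sum_{i<m}\psi(y_i)\le m(S+2\gamma)
$$
fall into at most $C(\eta)e^{m(S+2\gamma)}$ classes, any two sequences of a class being $\eta$-close at all times $0\le i\le m$.
\end{lemma}

\begin{proof}
Let $\Theta_T(y)=\prod_l\max\{1,e^{-\theta T}\sigma_l\}$, where the $\sigma_l$ are the singular values of $Df^T(y)$. By Oseledets' theorem, $\frac1T\int\log\Theta_T\,d\mu\to S$. Given $T$, take $\cU$ and $\rho_0$ small. Then a composition of $T$ maps of $\cU$ sends a ball of radius $\rho\le\rho_0$ containing $y$ into the $C\rho$-neighborhood of an ellipsoid with semi-axes $2\rho\sigma_l$. So the image is covered by $C_0\Theta_T(y)$ balls of radius $\rho e^{\theta T}$, with $C_0$ depending only on $M$. Put $\psi=\frac1T\log(C_0\Theta_T)$ with $T$ large.

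For each sequence in the statement there is a residue $i_0<T$ such that
\begin{equation}\label{branch}
\prod_{i<m,\ i\equiv i_0\ (T)}C_0\Theta_T(y_i)\le e^{m(S+2\gamma)}.
\end{equation}
Fix $i_0$ and a small $\eta'$. Cover the image of $B$ at time $i_0$ by $C(\eta')$ balls of radius $\eta'e^{-\theta m}$. Every $T$ steps, up to time $m$, cover the image of each ball as above with as few balls as possible. This produces trees of balls of radius at most $\eta'$, and each sequence follows some branch. In a tree, the reciprocals of the products of the branching numbers along the branches add up to $1$. So at most $e^{m(S+2\gamma)}$ branches of each tree are followed by sequences satisfying \eqref{branch}. Two sequences following one branch are always $\eta$-close if $\eta'$ is small.
\end{proof}

Write $B_m(x,\eta)=\{y:d(f^ix,f^iy)\le\eta\text{ for }0\le i<m\}$.

\begin{lemma}\label{window}
Let $\gamma'>0$. For every small $\eta>0$ and almost every $x$, uniformly in $0\le a<b\le N$ as $N\to\infty$,
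\begin{gather*}
\sum_{a\le i<b}\psi(f^ix)=(b-a)\int\psi\,d\mu+o(N),\\
\big|\log\mu(B_{b-a}(f^ax,\eta))+(b-a)h\big|\le\gamma'(b-a)+o(N).
\end{gather*}
\end{lemma}

\begin{proof}
The first estimate follows from Birkhoff's theorem by subtraction. By the Brin--Katok formula \cite{BK}, for small $\eta$ there is a set $G$ of positive measure on which $|\log\mu(B_m(\cdot,\eta))+mh|\le\gamma'm+C$ for all $m$. For almost every $x$, the gaps between visits to $G$ during $[-N,2N]$ are $o(N)$. By invariance of $\mu$, the number $\mu(B_{b-a}(f^ax,\eta))$ decreases when the interval $[a,b)$ grows. Now move $a$ to the previous and to the next visit.
\end{proof}

\begin{proposition}\label{avoid}
There is $\eta>0$ such that, for each $\eps\in(0,1)$, almost every $x$ has a number $k(x)$ with the following property for all $k\ge k(x)$. Let $n\ge0$, $j\ge k_n$ and $m=[j/\theta]$. If $y_n,\dots,y_{n+m}$ is a model orbit or an orbit of $f$, and $d(y_i,f^ix)\le\eta$ for $n\le i\le n+m$, then $y_n\notin R_j$.
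\end{proposition}

\begin{proof}
Choose $\eta$ so that $\psi$ varies by at most $\gamma$ over distances $\eta$, and so that Lemma \ref{window} holds for $\gamma'=\gamma$ and the radius $3\eta$. Let
$$
G_m=\Big\{w:\ \sum_{i<m}\psi(f^iw)\le m(S+\gamma),\quad\mu(B_m(w,3\eta))\le e^{-(h-2\gamma)m}\Big\}.
$$
Since $j\ge k_n$ forces $n\le j/\eps$, Lemma \ref{window} shows that, for almost every $x$ and all large $j$, we have $f^nx\in G_m$ for all relevant $n$.

Fix $j,n,k$, with $k$ so large that the models lie in $\cU$. Let $Z$ be the set of $w\in G_m$ for which some model orbit or $f$-orbit satisfies $y_n\in R_j$ and $d(y_{n+i},f^iw)\le\eta$ for $0\le i\le m$. Apply Lemma \ref{cover} to each ball of $R_j$. Points of $Z$ whose sequences are in one class lie in a single $B_m(w,3\eta)$ with $w\in G_m$. By \eqref{gap}, $Z$ is contained in a set of measure at most
$$
Ce^{\tau j}\,e^{m(S+2\gamma)}\,e^{-(h-2\gamma)m}\le Ce^{-\gamma m}.
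$$
For each $j$ there are $O(j^2)$ pairs $(n,k)$. The Borel--Cantelli lemma, applied to the sets $f^{-n}Z$, completes the proof.
\end{proof}

In particular, for $k\ge k(x)$ the forward orbit of $x$ is clean.

\subsection{Stable manifolds and hyperbolic sets}

\begin{proof}[Proof of Theorem \ref{stable}]
Since $h>0$, Ruelle's inequality shows that there is a negative exponent. Fix $\beta,\eps$ as in \eqref{be}, a typical $x$, $k\ge k(x)$, and a small $r\le\eta$. Let $W_n$ be the image under $\Psi_n$ of the part over $|v''|<1$ of the graph given by Lemma \ref{hp}(b) for $(F_t)_{t\ge n}$.

A point of $W_n$ starts a model orbit that stays $\eta$-close to the orbit of $x$. By Proposition \ref{avoid} this sequence is clean, so it is an orbit of $f$. Hence $f(W_n)\subset W_{n+1}$. By Lemma \ref{hp}(b) and \eqref{xi},
\begin{equation}\label{contr}
d(f^iy,f^iz)\le C\ell(x)e^{\eps n}e^{-(\chi-\eps)i}d(y,z),\qquad y,z\in W_n.
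\end{equation}
The size of $W_n$ is at least $C^{-1}re^{-2\beta n}/\ell(x)$. As $\beta$ is arbitrarily small, this proves the second assertion.

Conversely, suppose that $d(f^ny,f^nx)\le e^{-2\beta n}$ for large $n$. From some time on, the orbit of $y$ stays in the images of the unit boxes. It is then clean by Proposition \ref{avoid}, hence a model orbit, and so $f^ny\in W_n$ for large $n$. Let $\beta$ run through a sequence tending to $0$. By \eqref{contr}, every $y\in W^s(x)$ satisfies $\limsup\frac1n\log d(f^ny,f^nx)\le-\chi$. Therefore, for any one of these $\beta$,
$$
W^s(x)=\bigcup_{n\ge0}f^{-n}(W_n).
$$
This increasing union of embedded $C^1$ disks of the same dimension is an injectively immersed submanifold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{horse}]
We carry out Katok's construction \cite{K80} for the models, and then keep only the clean orbits.

Let $\chi=\min|\lambda_i|$ and fix $\beta,\eps$ as in \eqref{be}. We may choose $\tau$ so that Proposition \ref{avoid} also holds backward in time, with some $\theta^-$ in place of $\theta$; the proof is the same. Put
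$$
c=\min\{\eps,\theta,\theta^-\}/10,\qquad C_1=1+3\theta/c,\qquad 0<\gamma'\le\min\{\gamma/(2C_1),\delta/2\}.
$$
Choose $\eta_1$ so that Lemma \ref{window} holds for $\gamma'$ and the radii $\eta_1$ and $\eta_1/4$. Take a compact set $\Lambda$ of positive measure on which the terms $o(N)$ are uniform, $L$ is continuous, $\ell$ is bounded, and both versions of Proposition \ref{avoid} hold with one large $k$. Take $r\le\min\{\eta,\eta_1/4\}$ small, and then shrink $\Lambda$ so that its diameter is very small compared with $r$.

There are arbitrarily large $N$ with $\mu(\Lambda\cap f^{-N}\Lambda)\ge\mu(\Lambda)^2/2$. Let $\cS$ be a maximal $(N,\eta_1)$-separated subset of $\Lambda\cap f^{-N}\Lambda$. By Lemma \ref{window},
\begin{equation}\label{card}
\#\cS\ge e^{(h-\gamma')N-o(N)}.
\end{equation}
For $0\le t\le N$ put
$$
\kappa_t=k+\lceil\eps\min\{t,N-t\}\rceil,\qquad r_t=re^{-\beta\min\{t,N-t\}},
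$$
and extend $\kappa_t$ with period $N$. If $x\in\cS$, then $f^tx\notin R_j$ for $0\le t\le N$ and $j\ge\kappa_t$, because $x$ and $f^Nx$ lie in $\Lambda$. Use the charts with these radii $r_t$ along the segment from $x$ to $f^Nx$. There $\ell(f^tx)\le Ce^{\eps\min\{t,N-t\}}$. So, as in \eqref{xi}, the maps $f_{\kappa_t}$ are uniformly $C^1$-close to the hyperbolic matrices $e^{\pm\beta}\diag(A,B)$. The change of chart from the end of one segment to the start of another is $C^1$-close to the identity.

By the contraction principle, each $(x_i)\in\cS^\ZZ$ determines a unique sequence $y_{t+1}=f_{\kappa_t}(y_t)$, $t\in\ZZ$, in the unit boxes of the concatenated segments. It depends continuously on $(x_i)$ and satisfies $d(y_{iN+t},f^tx_i)\le r$. The derivatives along it satisfy a uniform cone condition.

\begin{claim}\label{small}
If $\kappa_t\le j\le cN$, then $y_t\notin R_j$.
\end{claim}

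\begin{proof}
The time $t$ is within $N/10$ of a multiple of $N$, which we take to be $0$. Both $j/\theta$ and $j/\theta^-$ are at most $N/10$. During $[-N/5,N/5]$ the sequence $(y_t)$ is a model orbit. It shadows the future of $x_0\in\Lambda$ and the past of $f^Nx_{-1}\in\Lambda$. Apply Proposition \ref{avoid} forward if $t\ge0$, and backward if $t<0$.
\end{proof}

For $0\le t<N$ and $j>cN$, let $m=[j/\theta]$ and $q=\lceil(t+m)/N\rceil$. Then $qN\le C_1m$ for large $N$. Call a word of $\cS^q$ \emph{$(t,j)$-forbidden} if it equals $(x_0,\dots,x_{q-1})$ for some sequence with $y_t\in R_j$.

\begin{claim}\label{large}
For large $N$, at most $e^{-\gamma m}(\#\cS)^q$ words are $(t,j)$-forbidden.
\end{claim}

\begin{proof}
By Lemma \ref{window} and the choice of $\eta$, we have $\sum_{i<m}\psi(y_{t+i})\le m(S+2\gamma)$. Lemma \ref{cover}, with precision $\eta_1/4$, divides the sequences with $y_t\in R_j$ into at most $Ce^{\tau j+m(S+2\gamma)}$ classes. Two words arising from one class have orbit segments that are $\eta_1$-close during $[t,t+m)$.

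Let $0\le a<b\le N$. The lower bound for balls of radius $\eta_1/4$ in Lemma \ref{window} shows that $f^a\Lambda$ is covered by $e^{(h+\gamma')(b-a)+o(N)}$ sets $B_{b-a}(\cdot,\eta_1/2)$. Use this for the remaining times $[0,t)$ and $[t+m,qN)$. As $\cS$ is separated, each class gives at most $e^{(h+\gamma')(qN-m)+o(N)}$ words. By \eqref{card} and \eqref{gap}, the proportion of forbidden words is at most
\[
\exp\big\{m(\tau\theta+S+2\gamma-h)+2\gamma'qN+o(m)\big\}\le e^{-\gamma m}.\qedhere
\]
\end{proof}

We conclude with a known counting argument (see \cite{Mi,Ro}). Let $b=\#\cS/2$, and let $\Phi_q$ be the total number of forbidden words of length $q$. By Claim \ref{large}, for large $N$,
$$
\sum_q\Phi_qb^{-q}\le N\sum_{j>cN}2^{C_1m/N}e^{-\gamma m}\le1 .
$$
Let $a_n$ count the words of length $n$ with no forbidden subword. If $a_{i+1}\ge ba_i$ for all $i<n$, then
$$
a_{n+1}\ge2ba_n-\sum_{q\le n+1}\Phi_qa_{n+1-q}\ge a_n\Big(2b-b\sum_q\Phi_qb^{-q}\Big)\ge ba_n .
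$$
So $a_n\ge b^n$. Any limit of shift averages of the uniform measures on these words has entropy at least $\log b$, and is carried by the subshift with no forbidden word.

For a sequence in this subshift, Claim \ref{small} shows that $y_t\notin R_j$ for all $t$ and all $j\ge\kappa_t$. Thus $(y_t)$ is an orbit of $f$, along which $Df=Df_{\kappa_t}$. These orbits form a uniformly hyperbolic compact invariant set $K$. Distinct sequences give $\eta_1/2$-separated orbits, so $h_{\rm top}(f|_K)\ge\frac1N\log b>h-\delta$ for large $N$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

We fold the stable leaves of a horseshoe inside its gaps. The folds come from slow rotations near a neutral fixed point, as in Ma\~n\'e's exchange of directions \cite{M84}.

Fix $a\in(0,1/2)$ with $\log2/\log(1/a)\in I$, and a compact interval $J$ slightly larger than $[0,1]$. Take smooth maps $\sigma_0,\sigma_1:J\to{\rm int}\,J$ with disjoint images such that $\sigma_0(0)=0$, $\sigma_1(1)=1$ and $\sigma_0'(0)=1$. Apart from this one value we require $a/2\le\sigma_i'<1$, with $\sigma_i'=a$ outside a small neighborhood of $0$. For a word $w$, let $\sigma_w$ be the corresponding composition. The $\sigma_i$ strictly decrease distances, so $\max_{|w|=n}|\sigma_wJ|\to0$. Let $\cC$ be the limit Cantor set.

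In a chart of $M$, let $g_0(x,y)=(\sigma_i^{-1}x,\sigma_iy)$ on $\sigma_i(J)\times J$, and extend $g_0$ to a smooth diffeomorphism. On $\Lambda=\cC\times\cC$ it is the full $2$-shift. Let $\mu$ be the $(\frac12,\frac12)$ Bernoulli measure. Its exponents are $\pm\lambda$, with $\lambda$ as close to $\log(1/a)$ as we wish, so we may assume $\log2/\lambda\in I$. Fix $\delta$ with $\log2/\lambda<\delta<2-sp$.

The $n$-th cylinder interval around a typical $x$ has length $e^{-n\lambda+o(n)}$. By Egorov's theorem there are compact sets $\Lambda'\subset\Lambda$, of measure arbitrarily close to $1$, whose projection to the $x$-axis is covered by $O(r^{-\delta})$ intervals of length $r$.

Let $g$ agree with $g_0$ on $\Lambda$. Say that $z=(x_0,y_0)\in\Lambda$ is \emph{$\rho$-blocked} for $g$ if there is no $1$-Lipschitz graph $x=\xi(y)$, $|y-y_0|\le\rho^2$, all of whose points $u$ satisfy $d(g^nu,g^nz)\le\rho$ for every $n\ge0$.

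\begin{lemma}\label{block}
Let $g$ be a smooth diffeomorphism equal to $g_0$ near $\Lambda$, and let $\kappa>0$. For every small $\rho$ there is a smooth $g'$, equal to $g_0$ near $\Lambda$ and arbitrarily close to $g$ in $C^1\cap W^{1+s,p}$, with a compact set of $\rho$-blocked points of measure greater than $1-3\kappa$.
\end{lemma}

\begin{proof}
Take $\rho$ so small that the $2\rho$-ball around each point of $\Lambda$ lies in one rectangle $\sigma_i(J)\times J$, and $g=g_0$ on it. Let $(\Gamma_t)$ be a smooth flow, compactly supported in the unit disk, that rotates the disk of radius $1-\kappa$ by the angle $\pi t/2$. Take $n$ large. Then take $V=(\sigma_0^l[0,1])^2$ so small that $\|(Dg_0^i)^{\pm1}\|<2$ on $V$ for $0\le i\le n$.

Pick $y_*\in(\sigma_0(1),\sigma_1(0))$, and $q$ such that $|\sigma_wJ|<\rho^2/2$ whenever $|w|\ge q$. The numbers $\sigma_w(y_*)$ are distinct and accumulate only on $\cC$. The set $Z=\cC\times\{\sigma_w(y_*):|w|\ge q\}$ is forward invariant and disjoint from $\Lambda$. For $z=(x,y)\in\Lambda$ put $z'=(x,\sigma_w(y_*))$, where $|w|=q$ and $y\in\sigma_w[0,1]$. Let $t(z)$ be the first time at which the $g_0$-orbit of $z'$ is in $V$. It is finite almost everywhere.

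Choose $\Lambda'$ as above, with $\mu(\Lambda')>1-\kappa$ and $t(z)\le t_*$ on $\Lambda'$. Let
$$
Y=\{g_0^{t(z)}z':\ z\in\Lambda,\ t(z)\le t_*\}.
$$
The sets $g_0^iY$, $0\le i\le n$, are disjoint, compact, and open in $Z\cup\Lambda$. The orbit of $z'$ meets $g_0^iY$ only at time $t(z)+i$. From now on everything is fixed except a radius $r\to0$.

The set $Y$ lies in finitely many horizontal lines. On each, center a row of open disks of radius $r$ with spacing $2r$. Keep the disks that contain a point $g_0^{t(z)}z'$ with $z\in\Lambda'$, and call their union $O$. There are $O(r^{-\delta})$ of them. By averaging over the offset of the rows, we find a compact $K\subset\Lambda'$ with $\mu(K)>1-3\kappa$ such that $g_0^{t(z)}z'$ is at distance less than $(1-\kappa)r$ from a center for every $z\in K$.

Let $\Gamma_t$ act on each disk by rescaling, and as the identity outside $O$. Put $g'=g\circ H$, where $H=g_0^i\circ\Gamma_{1/n}\circ g_0^{-i}$ on $g_0^iO$ for $0\le i<n$, and $H={\rm id}$ elsewhere. Then $\|DH-{\rm Id}\|\le C(\kappa)/n+o(1)$. The function $Dg'-Dg$ is bounded, has derivative $O(1/r)$, and is supported in a set of area $O(r^{2-\delta})$. By interpolation,
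$$
\|Dg'-Dg\|_{W^{s,p}}=O(r^{(2-\delta)/p-s})\to0 .
$$

Suppose that $z\in K$ is not $\rho$-blocked for $g'$, and put $t=t(z)$. Let $u$ be a point of the corresponding graph whose $y$-coordinate is within $O(r)$ of that of $z'$. Its $g'$-orbit is an $O(r)$-pseudo-orbit of $g_0$ with the itinerary of $z'$. Since $|\sigma_wJ|\to0$ uniformly, it stays $o(1)$-close to the $g_0$-orbit of $z'$ at all times: use the future itinerary for the $x$-coordinate and the past one for the $y$-coordinate. So it can meet $g_0^iO$ only at time $t+i$. Hence
$$
(g')^{t+n}u=g_0^n\,\Gamma_1\,g_0^tu,
$$
and the rest of the orbit is unperturbed. Its itinerary then forces $\Gamma_1g_0^tu$ to lie on the vertical line $\mathcal L$ through $g_0^tz'$.

Thus $\Gamma_1^{-1}(\mathcal L)$ contains a continuous graph over a $y$-interval that reaches below and above the disk containing $g_0^tz'$. Being connected, this graph contains the whole part of the simple curve $\Gamma_1^{-1}(\mathcal L)$ inside that disk. But that part includes a horizontal segment, a contradiction.
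\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
By the Arzel\`a--Ascoli theorem, a compact set of $\rho$-blocked points remains $\rho$-blocked after a $C^0$-small perturbation that does not change the map on $\Lambda$. Apply Lemma \ref{block} repeatedly, with $\kappa_i=2^{-i}$, $\rho_i\to0$, and sufficiently small perturbations. The limit $f$ is a $C^1$ diffeomorphism with $Df\in W^{s,p}$, and it has the same $1$-jet as $g_0$ on $\Lambda$. Almost every $z$ is $\rho_i$-blocked for all large $i$.

A local stable manifold at a typical $z$ would be a $C^1$ curve with vertical tangent at $z$. Its part over $|y-y_0|\le\rho^2$ would show that $z$ is not $\rho$-blocked for any small $\rho$.
\end{proof}

The case of equality in \eqref{ent} is not decided here. It contains the following.

\begin{question}
Let $f$ be an area-preserving $C^1$ surface diffeomorphism whose derivative has bounded variation. Does almost every point with non-zero exponents have a local stable manifold?
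\end{question}

\section{Proofs of Theorem \ref{vol} and Theorem \ref{geo}}

We treat both parts of Theorem \ref{vol} together. In part (1) we set $\phi_t={\rm id}$ and ignore the variable $t$. Apply Lemma \ref{model} with $D-s<\tau<D$. It suffices to work on an invariant subset of the set in the statement on which $\dim E^s$ is constant and the non-zero exponents have modulus at least some $\chi>0$. Fix $\beta,\eps$ as in \eqref{be}.

Let $\Omega_k$ be the closed set of points whose full $f$-orbit is clean. Since $\nu(R_j)\le Ce^{-(D-\tau)j}$ and $\nu$ is invariant,
\begin{equation}\label{omega}
\nu(M\setminus\Omega_k)\le Ce^{-(D-\tau)k}.
\end{equation}
We denote by $(g^nz)_{n\in\ZZ}$ the model orbit with $g^0z=z$.

\subsection{The volume of brackets}

A \emph{block} is a compact set $\Lambda$ of regular points on which $E^s$ and $E^u$ are continuous and the functions $\ell$ of both time directions are bounded by a constant $\ell_0$. Given $k$ and $b>0$, let $\Lambda^*$ be the set of points of $\Lambda\cap\Omega_k$ that visit $\Lambda$ with frequency at least $b$ in both time directions. Let $\xi_t$ be bounds for the non-linearity in the charts, valid at all points of $\Lambda^*$ and in both directions, and let $\Delta=\sum\xi_t$.

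Consider concentric balls $U$ and $U'$ of radii $ar$ and $2r$. Let $\bar\nu$ be the product of $\nu$ with the normalized Lebesgue measure on $\{|t|\le r\}$. For a compact set $\cA\subset(\Lambda^*\cap U)^2$, let $\cB(\cA)$ be the set of $(z,t)$ with $z,\phi_tz\in\overline{U'}$ and $|t|\le r$ such that, for some $(x,y)\in\cA$,
\begin{equation}\label{br}
d(g^i\phi_tz,f^ix)\le e^{-\beta i},\qquad d(g^{-i}z,f^{-i}y)\le e^{-\beta i}\qquad(i\ge0).
\end{equation}

\begin{proposition}\label{bracket}
Given $\Lambda$ and $b$, there are $a,c_*,C>0$, independent of $k$, such that if $r\le c_*$ and $\sup\xi_t\le c_*$, then
$$
(\nu\times\nu)(\cA)\le Ce^{C\Delta}\,\nu(U)\,\bar\nu(\cB(\cA)).
$$
\end{proposition}

\begin{proof}
By Fatou's lemma there are $n,n'$, both arbitrarily large, for which $\cA'=\cA\cap(f^{-n}\Lambda\times f^{n'}\Lambda)$ carries at least the fraction $b^2/2$ of the measure of $\cA$. For $x\in\Lambda^*\cap f^{-n}\Lambda$ and $\rho\le1$, define the tube
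$$
T^+(x,\rho)=\Psi_0\{v:\ |v''|\le\rho,\ |P_n(v)|\le\rho\},
$$
and write $J^+(x)=J_n$. Lemma \ref{hp}(c) gives a form of the Bowen--Ruelle volume lemma \cite{BR}: up to a factor $Ce^{C\Delta}$,
\begin{equation}\label{tube}
\nu(T^+(x,\rho))\asymp(r\rho)^D/J^+(x).
\end{equation}
Define $T^-(y,\rho)$ and $J^-(y)$ in the same way for $y\in\Lambda^*\cap f^{n'}\Lambda$. Put $\rho_0=1/(2\ell_0)$ and $T^\pm=T^\pm(\cdot,\rho_0)$.

\begin{claim}\label{overlap}
For every $z$,
$$
\int_{\Lambda^*\cap f^{-n}\Lambda}\frac{\mathbf 1_{T^+(x)}(z)}{\nu(T^+(x))}\,d\nu(x)\le Ce^{C\Delta},
$$
and likewise for $T^-$.
\end{claim}

\begin{proof}
Consider the distance $d_n(y,z)=\max_{0\le i\le n}r_i^{-1}e^{\eps\min\{i,n-i\}}d(g^iy,g^iz)$. Lemma \ref{hp}(a) and the bound $\ell(f^ix)\le\ell_0e^{\eps\min\{i,n-i\}}$ give
$$
T^+(x,\rho)\subset\{d_n(x,\cdot)\le\rho\}\subset T^+(x,\ell_0\rho),\qquad\rho\le1/\ell_0 .
$$
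Among the $x$ with $z\in T^+(x)$, choose $x_1$ whose tube has at most twice the infimum of the volumes. Every such $x$ satisfies $d_n(x,x_1)\le2\rho_0$, so it lies in $T^+(x_1,1)$. The integral is therefore at most $2\nu(T^+(x_1,1))/\nu(T^+(x_1))$, and \eqref{tube} applies.
\end{proof}

\begin{claim}\label{cross}
For $(x,y)\in\cA'$, the set $Q(x,y)=\{(z,t):|t|\le r,\ \phi_tz\in T^+(x),\ z\in T^-(y)\}$ satisfies
$$
\nu(T^+(x))\,\nu(T^-(y))\le Ce^{C\Delta}\,\nu(U)\,\bar\nu(Q(x,y)).
$$
\end{claim}

\begin{proof}
Let $P^+$ be the map $P_n\circ\Psi_0^{-1}$ of $x$, and $P^-$ the backward one of $y$. The map $\Xi(z,t)=(P^+(\phi_tz),P^-(z))$ acts between spaces of the same dimension $\bar D$, which is $D$ in part (1) and $D+1$ in part (2).

Let $|w^\pm|\le a$, and work in normal coordinates at $x$ magnified by $1/r$. By Lemma \ref{hp}(c) and the continuity of $E^u$ on $\Lambda$, the level sets $\{P^+=w^+\}\cap T^+(x)$ and $\{P^-=w^-\}\cap T^-(y)$ contain disks that are $C^1$-close to the centered disks of radius $\rho_0/(2\ell_0)$ in $E^s(x)$ and $E^u(x)$. With time magnified too, $\phi_tz$ is $C^1$-close to $z+tX(x)$. The errors tend to $0$ with $a$ and $c_*$.

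Now $E^s$, $E^u$ and, in part (2), $X$ span the tangent space, uniformly on $\Lambda$. By the inverse function theorem, some $(z,t)\in Q(x,y)$ has $\Xi(z,t)=(w^+,w^-)$. So $\Xi(Q(x,y))$ contains a ball of radius $a$. By Lemma \ref{hp}(c), the Jacobian of $\Xi$ is at most $Ce^{C\Delta}J^+(x)J^-(y)r^{-\bar D}$. Hence $r^D\le Ce^{C\Delta}J^+(x)J^-(y)\,\bar\nu(Q(x,y))$, and we conclude by \eqref{tube}.
\end{proof}

Divide the inequality of Claim \ref{cross} by its left side, integrate over $\cA'$, and use Claim \ref{overlap}. We obtain
$$
(\nu\times\nu)(\cA')\le Ce^{C\Delta}\,\nu(U)\,\bar\nu(\cB_{n,n'}),
$$
where $\cB_{n,n'}$ is defined like $\cB(\cA)$, with the two conditions in \eqref{br} imposed only for $i\le n$ and $i\le n'$ respectively. Indeed, this set contains every $Q(x,y)$. By compactness of $\cA$, the sets $\cB_{n,n'}$ decrease to $\cB(\cA)$.
\end{proof}

\subsection{The Hopf argument}

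Fix a refining sequence of finite partitions $\cP_l$ with piecewise smooth boundaries and diameters tending to $0$. By the Borel--Cantelli lemma, for almost every $x$ and every $l$,
\begin{equation}\label{bdry}
d(f^ix,\partial\cP_l)>e^{-\beta|i|}\quad\text{for all large }|i|.
\end{equation}
The Pinsker algebra $\Pi$ of $(f,\nu)$ contains the invariant sets. It is generated by the future tails of the $\cP_l$, and also by their past tails \cite{Rok}. So each $E\in\Pi$ equals, mod $0$, the lower limit $E^+$ of a sequence of future tail sets, and similarly a set $E^-$ for the past. If $x$ satisfies \eqref{bdry} and $d(f^iz,f^ix)\le e^{-\beta i}$ for $i\ge0$, then $z\in E^+$ if and only if $x\in E^+$. The same holds for $E^-$ in backward time.

\begin{proof}[Proof of Theorem \ref{vol}]
Let $\mathcal F$ be $\Pi$ in part (1), and the algebra of flow-invariant sets in part (2). Take $E\in\mathcal F$. Let $\cA\subset(\Lambda^*\cap U)^2$ be a compact set of pairs with $x\in E^+$ and $y\notin E^-$, both satisfying \eqref{bdry}. If $(z,t)\in\cB(\cA)$ and both $z$ and $\phi_tz$ lie in $\Omega_k$, then $\phi_tz\in E^+$ and $z\notin E^-$. Such pairs $(z,t)$ form a null set. Hence $\bar\nu(\cB(\cA))\le2\nu(U'\setminus\Omega_k)$, and Proposition \ref{bracket} gives
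\begin{equation}\label{hopf}
\nu(E\cap\Lambda^*\cap U)\ \nu(E^c\cap\Lambda^*\cap U)\le Ce^{C\Delta}\,\nu(U)\,\nu(U'\setminus\Omega_k).
\end{equation}

\smallskip\noindent\emph{The algebra $\mathcal F$ is atomic on the set in the statement.}
Otherwise, choose a block $\Lambda$ inside the non-atomic part, and $k,b$ with $\nu(\Lambda^*)>0$. Center $U$ at a density point of $\Lambda^*$ and let $r\to0$. By \eqref{xi}, $\Delta\to0$, so the right side of \eqref{hopf} is $o(\nu(U)^2)$. But for each $r$ some $E\in\mathcal F$ cuts $\Lambda^*\cap U$ into two parts of equal measure. This is a contradiction.

\smallskip\noindent\emph{In the Anosov case $\mathcal F$ is trivial.}
An adapted metric lets us take $\Lambda=M$ with $\ell$ constant, and $\Lambda^*=\Omega_k$. By Lemma \ref{model}(3), one small $r$ satisfies the hypotheses of Proposition \ref{bracket} for all large $k$. Splitting the sum $\Delta$ at $t=3k/\beta$, we get
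$$
\Delta\le C\sum_{t\le3k/\beta}\omega(Ce^{-\beta t})+C=o(k).
$$
By \eqref{omega}, the right side of \eqref{hopf} tends to $0$ as $k\to\infty$. So every ball of radius $ar$ lies, mod $0$, in $E$ or in $E^c$. Since $M$ is connected, $E$ is trivial. This completes part (2).

\smallskip\noindent\emph{The Bernoulli property.}
In part (1), let $Y$ be one of the atoms of $\Pi$ just found. Then $f^qY=Y$ for some $q$, and $f^q|_Y$ has trivial Pinsker algebra, so it is mixing. Fix $l$. Choose a block $\Lambda\subset Y$ on which \eqref{bdry} holds for $\cP_l$ and all $|i|\ge n_0$, and choose $k,b,U$ as in the first step. Let $\pi^+(x)$ and $\pi^-(x)$ be the $\cP_l$-itineraries of $x$ at times $i\ge n_0$ and $i\le-n_0$.

Suppose that the law of $(\pi^+,\pi^-)$ on $Y$ is singular with respect to the product of its marginals. Then some Borel set $G$ contains $(\pi^+z,\pi^-z)$ for almost every $z\in Y$, but contains $(\pi^+x,\pi^-y)$ for almost no $(x,y)\in Y^2$. Take a compact $\cA\subset(\Lambda^*\cap U)^2$ of measure at least $\nu(U)^2/2$ on which $(\pi^+x,\pi^-y)\notin G$. Every $z\in\cB(\cA)\cap\Lambda^*$ has $(\pi^+z,\pi^-z)\notin G$. Therefore $\nu(\cB(\cA))\le\nu(U'\setminus\Lambda^*)=o(\nu(U))$, contrary to Proposition \ref{bracket}.

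Consequently, the process defined by $f^q|_Y$ and $\bigvee_{i<q}f^{-i}\cP_l$ has an absolute regularity coefficient smaller than $1$. For a mixing stationary process, these coefficients either all equal $1$ or tend to $0$ (Berbee \cite{Be}; see \cite[\S4]{Bra}). So the process is weak Bernoulli. Weak Bernoulli processes are Bernoulli, and so is any increasing limit of Bernoulli factors \cite{Or}. Letting $l\to\infty$ proves part (1).
\end{proof}

\subsection{Sobolev regularity from averaging along geodesics}

The gain of regularity below is a case of the velocity averaging principle of \cite{GLPS}.

\begin{proof}[Proof of Theorem \ref{geo}]
Identify the unit tangent bundle with the smooth bundle $M$ of directions. The identification is $C^2$, the geodesic vector field is $C^1$, and the Liouville measure has a continuous positive density. In negative curvature the flow is Anosov: the usual cone argument uses only the Jacobi equation, which holds for $C^2$ metrics by approximation. It remains to prove \eqref{sob} for $f=\phi_{t_0}$, with $t_0$ small and $p=1$. We work in a chart.

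The flow solves $\dot q=v$, $\dot v=-\Gamma(q)(v,v)$, with $C^1$ Christoffel symbols. Its derivative along the orbit of $z$ solves $\dot Y=A(\phi_tz)Y$, $Y(0)={\rm Id}$. Here $A$ is a finite sum of terms $a(q)P(v)$, where $P$ is a matrix polynomial and $a$ is continuous; we may take $a$ compactly supported. Replace each $a$ by $a*\varphi_j$ to get $A_j$, and let $\dot Y_j=A_j(\phi_tz)Y_j$, $Y_j(0)={\rm Id}$. Then $Y_j(t_0)$ is $Ce^j$-Lipschitz in $z$.

Put $I_j(t)=\int_0^t(A-A_j)(\phi_uz)\,du$. Integrating by parts in the identity
$$
Y(t_0)-Y_j(t_0)=Y_j(t_0)\int_0^{t_0}Y_j^{-1}(A-A_j)Y\,dt,
$$
we obtain
\begin{equation}\label{duh}
|Y(t_0)-Y_j(t_0)|\le C|I_j(t_0)|+C\int_0^{t_0}|I_j(t)|\,dt .
\end{equation}

Write $a-a*\varphi_j=\sum_{i\ge j}b_i$ with $b_i=a*(\varphi_{i+1}-\varphi_i)$. Then $|b_i|\le C$, $|\nabla b_i|\le Ce^i$, and $|\hat b_i(\zeta)|^2\le Ce^{-i}|\zeta|\,|\hat a(\zeta)|^2$. Let $l=e^{-3i/4}$, and for a Euclidean unit vector $w$ put
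$$
\bar b_i(q,w)=\frac1l\int_0^lb_i(q+uw)\,du .
$$
The integral of $\min\{1,(l\,\zeta\cdot w)^{-2}\}$ over the unit sphere is at most $C/(l|\zeta|)$. By Plancherel's theorem,
$$
\iint|\bar b_i|^2\,dq\,dw\le C\int\frac{|\hat b_i(\zeta)|^2}{l|\zeta|}\,d\zeta\le Ce^{-i/4}.
$$

A geodesic arc of Euclidean length $l$ stays within $Cl^2$ of its initial tangent line. So $\bar b_i(q,v/|v|)$ differs by $O(e^il^2)$ from the average of $b_i$ over this arc. Since $P(v)/|v|$ is Lipschitz in Euclidean arc length,
$$
\int_0^tb_i(q)P(v)\,du=\int_0^t\bar b_i(q,v/|v|)P(v)\,du+O(l+e^il^2).
$$
The Liouville measure is invariant and comparable to $dq\,dw$. Hence the right side has $L^1$ norm $O(e^{-i/8})$ as a function of $z$. Summing over $i\ge j$ and using \eqref{duh}, we see that $Df$ is within $Ce^{-j/8}$, in $L^1$, of a $Ce^j$-Lipschitz function. Thus, for every translation vector $u$,
$$
\|Df(\cdot+u)-Df\|_{L^1}\le C\inf_j\big(e^{-j/8}+e^j|u|\big)\le C|u|^{1/9},
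$$
and $f\in\Diff^1_{1/9,\,1}(M)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} F.~Abdenur, C.~Bonatti, and S.~Crovisier, \emph{Nonuniform hyperbolicity for $C^1$-generic diffeomorphisms}, Israel J. Math. \textbf{183} (2011), 1--60.

\bibitem{An} D.~V. Anosov, \emph{Geodesic flows on closed Riemannian manifolds of negative curvature}, Trudy Mat. Inst. Steklov. \textbf{90} (1967).

\bibitem{AB} A.~Avila and J.~Bochi, \emph{Nonuniform hyperbolicity, global dominated splittings and generic properties of volume-preserving diffeomorphisms}, Trans. Amer. Math. Soc. \textbf{364} (2012), 2883--2907.

\bibitem{ACW} A.~Avila, S.~Crovisier, and A.~Wilkinson, \emph{$C^1$ density of stable ergodicity}, arXiv:1709.04983.

\bibitem{Be} H.~Berbee, \emph{Random walks with stationary increments and renewal theory}, Mathematical Centre Tracts, vol.~112, Amsterdam, 1979.

\bibitem{BCS} C.~Bonatti, S.~Crovisier, and K.~Shinohara, \emph{The $C^{1+\alpha}$ hypothesis in Pesin theory revisited}, J. Mod. Dyn. \textbf{7} (2013), 605--618.

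\bibitem{BR} R.~Bowen and D.~Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. \textbf{29} (1975), 181--202.

\bibitem{Bra} R.~Bradley, \emph{Basic properties of strong mixing conditions. A survey and some open questions}, Probab. Surv. \textbf{2} (2005), 107--144.

\bibitem{Br} M.~Brin, \emph{Ergodicity of the geodesic flow}, appendix to W.~Ballmann, Lectures on spaces of nonpositive curvature, Birkh\"auser, 1995.

\bibitem{BK} M.~Brin and A.~Katok, \emph{On local entropy}, Lecture Notes in Math., vol.~1007, Springer, 1983, pp.~30--38.

\bibitem{BW} K.~Burns and A.~Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. \textbf{171} (2010), 451--489.

\bibitem{CZ} A.~P. Calder\'on and A.~Zygmund, \emph{Local properties of solutions of elliptic partial differential equations}, Studia Math. \textbf{20} (1961), 171--225.

\bibitem{CMZ} Y.~Cao, Z.~Mi, and R.~Zou, \emph{$C^1$ Pesin (un)stable manifolds without domination}, arXiv:2402.11263.

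\bibitem{CMZ2} Y.~Cao, Z.~Mi, and R.~Zou, \emph{Stable manifolds, horseshoes and Lyapunov exponents for $C^1$ diffeomorphisms without domination}, arXiv:2512.01269.

\bibitem{DGT} N.~Ding, S.~Gan, and Y.~Tong, \emph{SRB measures for $C^{1+{\rm Dini}}$ diffeomorphisms}, arXiv:2607.13530.

\bibitem{Ge} K.~Gelfert, \emph{Horseshoes for diffeomorphisms preserving hyperbolic measures}, Math. Z. \textbf{283} (2016), 685--701.

\bibitem{GLPS} F.~Golse, P.-L. Lions, B.~Perthame, and R.~Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988), 110--125.

\bibitem{HPS} M.~Hirsch, C.~Pugh, and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math., vol.~583, Springer, 1977.

\bibitem{Ho} E.~Hopf, \emph{Statistik der geod\"atischen Linien in Mannigfaltigkeiten negativer Kr\"ummung}, Ber. Verh. S\"achs. Akad. Wiss. Leipzig \textbf{91} (1939), 261--304.

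\bibitem{Ja} S.~Jaffard, \emph{Multifractal formalism for functions. I}, SIAM J. Math. Anal. \textbf{28} (1997), 944--970.

\bibitem{K80} A.~Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES \textbf{51} (1980), 137--173.

\bibitem{KH} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem{KS} A.~Katok, J.-M. Strelcyn, F.~Ledrappier, and F.~Przytycki, \emph{Invariant manifolds, entropy and billiards; smooth maps with singularities}, Lecture Notes in Math., vol.~1222, Springer, 1986.

\bibitem{M84} R.~Ma\~n\'e, \emph{Oseledec's theorem from the generic viewpoint}, Proc. ICM (Warsaw, 1983), PWN, 1984, pp.~1269--1276.

\bibitem{Mi} J.~Miller, \emph{Two notes on subshifts}, Proc. Amer. Math. Soc. \textbf{140} (2012), 1617--1622.

\bibitem{Or} D.~Ornstein, \emph{Ergodic theory, randomness, and dynamical systems}, Yale University Press, 1974.

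\bibitem{P76} Y.~Pesin, \emph{Families of invariant manifolds that correspond to nonzero characteristic exponents}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976), 1332--1379.

\bibitem{P77} Y.~Pesin, \emph{Characteristic Ljapunov exponents, and smooth ergodic theory}, Uspehi Mat. Nauk \textbf{32} (1977), no.~4, 55--112.

\bibitem{NS} \emph{Pesin's entropy formula for non-smooth maps and flows}, preprint, arXiv:2612.11268.

\bibitem{P84} C.~Pugh, \emph{The $C^{1+\alpha}$ hypothesis in Pesin theory}, Publ. Math. IH\'ES \textbf{59} (1984), 143--161.

\bibitem{Rok} V.~A. Rokhlin, \emph{Lectures on the entropy theory of measure-preserving transformations}, Russian Math. Surveys \textbf{22} (1967), no.~5, 1--52.

\bibitem{Ro} M.~Rosenfeld, \emph{Another approach to non-repetitive colorings of graphs of bounded degree}, Electron. J. Combin. \textbf{27} (2020), Paper 3.43.

\bibitem{R78} D.~Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. \textbf{9} (1978), 83--87.

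\bibitem{R79} D.~Ruelle, \emph{Ergodic theory of differentiable dynamical systems}, Publ. Math. IH\'ES \textbf{50} (1979), 27--58.

\end{thebibliography}

\end{document}
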